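# Invariant circles of the standard map: necessity of the Brjuno condition

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study the standard map near the integrable case, with an irrational rotation number $\alpha$. If the Brjuno sum of $\alpha$ diverges, there are arbitrarily small real parameters for which the map has no invariant circle of rotation number $\alpha$. No regularity of the circle is assumed, and the divergence may be arbitrarily slow. The critical function of the real standard map is therefore positive exactly at Brjuno numbers. The proof carries the positivity of the semi-standard coefficients over to real parameters.

## 1. Introduction

The standard map $F_k$ of the cylinder $(\mathbb R/2\pi\mathbb Z)\times\mathbb R$ is given by

$$\begin{cases}x_{n+1}=x_n+y_n-2k\sin x_n\\ y_{n+1}=y_n-2k\sin x_n.\end{cases}\tag{1}$$

An *invariant circle* is a non-contractible invariant Jordan curve. By Birkhoff's theorem it is a Lipschitz graph, so it has a rotation number $\alpha=\lim x_n/2\pi n$. The *critical function* $k_c(\alpha)$ is the supremum of the $k_0\ge0$ such that $F_k$ has an invariant circle of rotation number $\alpha$ for all $k\in[0,k_0]$. We determine the irrational numbers at which it is positive.

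In the variable $X_n=\ln(ke^{ix_n})$, system (1) reads

$$X_{n+1}-2X_n+X_{n-1}=-e^{X_n}+k^2e^{-X_n}.\tag{2}$$

For $k=0$ this is the semi-standard map, whose linearization has positive coefficients. Marmi [M90] and Davie [D94] used this fact to show that the radius of convergence is comparable to $e^{-2B(\alpha)}$. Here $B(\alpha)=\sum\ln q_{n+1}/q_n$ is the Brjuno sum, formed with the denominators of the convergents of $\alpha$. Chavaudret and Marmi [CM21] studied the extension to several positive Fourier modes.

For the standard map, Berretti and Gentile [BG01], completing Davie's upper bound, proved that the radius of convergence of the Lindstedt series is also comparable to $e^{-2B(\alpha)}$. In particular $k_c(\alpha)>0$ if $B(\alpha)<\infty$. Divergence of the series does not rule out invariant circles at real parameters: near resonances, circles are observed well beyond its radius of convergence [CL00]. The relation between $k_c$ and $B$ has been studied numerically since Marmi and Stark [MS92]; see [BG03].

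Destruction results are known when the perturbation may be designed for $\alpha$. Mather [Ma88] destroyed Liouville circles by smooth perturbations. Forni [F94] used analytic perturbations when $\ln q_{n+1}/q_n\not\to0$. Bounemoura [Bo18] destroyed the analytic conjugacy, but not the circle, for every non-Brjuno number. In one complex dimension, the Brjuno condition is necessary for the linearization of the quadratic polynomial [Y95], and was recently shown to be necessary for all polynomials [DLZ26].

The main result is the following.

**Theorem 1.** *Let $\alpha$ be irrational with $B(\alpha)=\infty$. There are arbitrarily small $k>0$ for which $F_k$ has no invariant circle of rotation number $\alpha$.*

Together with [BG01] and [D94], this gives:

**Corollary 2.** *For irrational $\alpha$, the following are equivalent:*

1. *$B(\alpha)<\infty$;*
2. *$k_c(\alpha)>0$;*
3. *for all small $k$, $F_k$ has an analytic invariant circle on which it is analytically conjugate to the rotation by $\alpha$;*
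4. *the semi-standard map is analytically linearizable at $\alpha$.*

**Remark:** The existence of a circle is a closed condition on $k$, so Theorem 1 gives open intervals accumulating at $0$. We do not prove that the circle is absent for *every* small $k\neq0$, and we do not estimate $k_c$ at Brjuno numbers.

The proof has three parts. In Section 4 we build normal forms for complex $k$. Crossing a convergent costs twice its Brjuno term in the width of analyticity, and costs less only where a holomorphic function, essentially Greene's residue [Gr79], is abnormally small. In Section 5 we show that the separatrices of the resonance split at $k=0$, with a bound uniform in the resonance, and that an invariant circle would force them to split far less. In Section 6 we connect $k=0$ to a real parameter by a path along which the residue is not abnormally small.

Several ingredients come from earlier work. Lemma 3 follows Davie's argument. The use of the semi-standard map near the singularity of a separatrix is due to Lazutkin [La89]. Positivity was used to prove splitting at a fixed point in [HM93, Su94, GS01]. The averaging lemma is that of Neishtadt and Lochak [N84, Lo92], and the slow passage near a periodic orbit goes back to [Ma88]. For potential theory in parameter spaces of small divisor problems, see [Y95, PM01].

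## 2. Notations

Put $\omega=2\pi\alpha$. For a convergent $p/q$, with next denominator $q^+$, put

$$\omega_0=\frac{2\pi p}{q},\qquad \gamma=|\omega-\omega_0|\in\Big[\frac{\pi}{qq^+},\frac{2\pi}{qq^+}\Big],\qquad \beta=\frac{\ln q^+}{q}.$$

Recall that $\|n\alpha\|_{\mathbb Z}\ge1/(2q)$ for $0<n<q$. The letters $C,c$ denote positive absolute constants. All denominators are taken large, and $o(1)$ refers to this limit.

**Stages.** Start from a large denominator $Q_0$. Let $q_i$ be the denominator with $q_i<Q_i^5\le q_i^+$, and set $Q_{i+1}=q_i^+$ and $\eta_i=Q_i^{-1/5}$. These data form *stage* $i$; the index is often omitted. Note that $Q\le q$.

A stage is *significant* if $\beta\ge1/\ln\ln q$. The skipped convergents contribute a finite amount to $B(\alpha)$. So do the non-significant stages, since each has either $\beta\le q^{-1/2}$ or $q^+\ge e^{\sqrt q}$. More precisely, the sum of $2\beta+\eta$ over the non-significant stages following a significant stage $i$ is at most $C/\ln q_i$. Thus, if $B(\alpha)=\infty$, the sum of $\beta$ over the significant stages is infinite.

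**The flow.** Let $\langle t\rangle\in[-\frac12,\frac12)$ be $t$ modulo $1$, and let

$$H=\tfrac12y^2-2k\cos(x-\langle t\rangle y).$$

The quantity $x-\langle t\rangle y$ is constant on each period. It follows that the time-one map is $F_k$, up to a vertical shear. We allow complex $k,x,y$. An object is *symmetric* if it respects complex conjugation and the reversibility $(x,y,t)\mapsto(-x,y,-t)$.

## 3. Analysis of the semi-standard linearization

For a frequency $\nu$, put $D_n=4\sin^2(n\nu/2)$. The formal linearization is defined by

$$\Phi=\sum_{n\ge1}\Phi_nz^n,\qquad ze^{\Phi}=\sum_{n\ge1}V_nz^n,\qquad \Phi_n=V_n/D_n.$$

Thus $V_1=1$ and

$$(n-1)V_n=\sum_{m=1}^{n-1}m\,\Phi_mV_{n-m}.\tag{3}$$

For real $\nu$ all terms are positive, and $V_n\ge4^{-n}$. Put

$$b(Q)=\max_{n\le\sqrt Q}\ \frac1n\ln\frac{\Phi_n(\omega)}8 .$$

Since $D_n(\omega)\ge cQ^{-2}$ for $n<Q$, we have $|b(Q)|\le C\ln Q$.

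**Lemma 3.** *At every stage,*

$$\tfrac1q\ln V_q(\nu)\ge b(Q)-\eta/2\quad(\nu=\omega,\omega_0),\qquad b(q^+)\ge b(Q)+2\beta-\eta .$$

**Proof:** By (3), $V_{n+m}\ge\frac m{n+m}\Phi_mV_n$. Taking $m=n$ and using $D_{2n}\le4D_n$ gives $\Phi_{2n}/8\ge(\Phi_n/8)^2$.

For $n\le\sqrt Q$ write $q=ln+r$ with $1\le r\le n$, and expand $l$ in base $2$. This gives

$$V_q\ge4^{-n}q^{-1-\log_2q}(\Phi_n/8)^l .$$

Replacing $\omega$ by $\omega_0$ multiplies each $D_m$, $m\le n$, by $1+O(q^{-1/2})$. The first inequality follows.

If $q^2\le q^+$, the second follows from $\Phi_q(\omega)\ge V_q(\omega)(q^+/2\pi)^2$. Otherwise $2\beta\le\eta$, and it follows from the monotonicity of $b$. $\Box$

From now on $V_n=V_n(\omega_0)$. For small $k$ there is a unique orbit near $x_j=j\omega_0$ with $x_{-j}=-x_j$ and $x_{j+q}=x_j+2\pi p$. Let $\mathcal R(k)+2$ be the trace of its monodromy matrix.

**Lemma 4.** $\mathcal R(k)=-2q^3V_qk^q+O(k^{q+1})$.

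**Proof:** Write $\Delta$ for the second difference. Solve $-\Delta x_j=2k\sin x_j-c(\theta)$ for a constant $c(\theta)$ and a $q$-periodic sequence $x_j-j\omega_0$ of mean $\theta$. The function $c$ is a power series in $ke^{i\theta}$ and $ke^{-i\theta}$, odd and $2\pi/q$-periodic in $\theta$. Setting the second variable to zero shows that $c=2V_qk^q\sin q\theta+O(k^{q+1})$.

At $\theta=0$, the periodic operator $\mathcal L=-\Delta-2k\cos x_j$ satisfies $\mathcal L\,\partial_\theta x=-c'(0)\mathbf 1$. So its small eigenvalue is $-c'(0)(1+O(k))$. The product of the other eigenvalues is $q^2+O(k)$. Finally $\mathcal R=\det\mathcal L$ by Hill's formula. $\Box$

## 4. Normal forms and the Brjuno sum

Let $\Omega$ be an open neighbourhood of $0$, and let $s>0$ be a function such that $s+\ln|k|$ is continuous on $\Omega$. A *chart of level $Q$ and width $s$* is a symmetric family of locally injective symplectic changes of variables $(\theta,I)\mapsto(x,y)$. It is Lipschitz and $1$-periodic in $t$, and holomorphic on

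$$k\in\Omega\setminus\{0\},\qquad|\mathrm{Im}\,\theta|<s(k)+2Q^{-1/4},\qquad|I|<Q^{-4}.$$

We require the following.

- The functions $x-\theta$ and $y$ are bounded and $2\pi$-periodic in $\theta$.
- The Hamiltonian becomes $h(I)+f(\theta,I,t)$, with $h'(0)=\omega$, $|h''-1|\le\frac14$ and $|f|\le Q^{-1000}$.
- At $t=0$ one has $|x-\theta|\le C\ln Q$, and $|\partial_\theta x-1|\le\frac14$ for real $\theta$.

The next two lemmas are proved in the appendix.

**Lemma 5.** *There is an absolute constant $C_0$ such that, at every stage, there is a chart of level $Q$ over $|k|<Q^{-C_0}$, of width $-\ln|k|-b(Q)-10\eta$. In it, both bounds $\frac14$ can be replaced by $\frac18$.*

**Lemma 6.** *Let $qr$ be small and $a\ge C(qr)^{1/2}$. Suppose that, on a strip and for $|I|<4r$, the Hamiltonian is*

$$\omega_0I+g_0(I)+g_*(\phi,I)+f(\theta,I,t),\qquad\phi=\theta-\omega_0t.\tag{4}$$

*Here $g_0(0)=g_0'(0)=0$, $|g_0''-1|\le\frac12$, $g_*$ is $2\pi/q$-periodic with mean zero, $|g_*|\le r^2$ and $|f|\le\epsilon\le r^{10}$.*

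*On the strip narrowed by $a$, and for $|I|<r$, there is a symplectic change within $\epsilon r^{-4}$ of the identity which restores the form (4) with $|f|\le\exp(-(qr)^{-1/4})$. It changes $g_0$ and $g_*$ by at most $C\epsilon$, and preserves symmetry and holomorphic dependence on $k$.*

Given a chart of level $Q$, centre $I$ at the point where $h'=\omega_0$. Apply Lemma 6 with $r=\max(10^3\gamma,q^{-20})$ and $a=Q^{-1/4}$. We obtain the *resonant normal form*

$$g=g_0+g_*=g_0(I)+\sum_{l\ge1}g_l(I)\cos lq\phi,\qquad|g_l|\le e^{-lq(s+Q^{-1/4})}.\tag{5}$$

Define

$$\mathcal C(k)=-\tfrac12q^2g_0''(0)\,g_1(0).$$

Then $|\mathcal C|\le e^{-qs}$, so $\mathcal C/k^q$ is holomorphic on $\Omega$. At a significant stage $r=q^{-20}$, and the remainder is at most $e^{-q^4}$.

**Lemma 7.** *Assume $\beta\le q$. Let $\tau=0$, or let the stage be significant and $0\le\tau\le\beta/2$. A chart of level $Q$ and width $s$ yields a chart of level $q^+$ over $\{s'>0\}$, of width*

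$$s'=\min\big(s+\tau,\ -\tfrac1q\ln|\mathcal C|\big)-2\beta-\eta .$$

**Proof:** Let $\hat s\ge s$ be the minimum in this formula. For $|I|\le40\gamma$ we have $|g_1(I)|\le2e^{-q\hat s}$. This is (5) when $\tau=0$. At a significant stage it follows from Cauchy's estimate $|g_1(I)-g_1(0)|\le Cq^{20}\gamma e^{-qs}$.

The harmonics $l\ge2$ are estimated by (5) and $\tau\le\beta$. On $|\mathrm{Im}\,\phi|<\hat s-2\beta-Q^{-1/4}$ we get

$$|g_*|\le Ce^{-2q\beta-qQ^{-1/4}}\le\gamma^2q^{-1000}.$$

Since $\gamma\ge e^{-2q^2}$, the remainder is smaller than $\gamma^{2000}$. Apply Lemma 6 again, with $r=10\gamma$. The remainder becomes at most $\exp(-c(q^+)^{1/4})$.

Consider the disc of radius $\gamma/2$ about the point where $g_0'=\omega-\omega_0$. On it $|g_0'|\ge\gamma/4$. The implicit function theorem solves $g(\phi,J+\nu(\phi,J))=\tilde g(J)$, with $\nu$ of mean zero and $|\nu|\le C\gamma q^{-1000}$. The generating function $J\phi+\int_0^\phi\nu$ removes the angle from $g$. This change is symmetric, and it is $1$-periodic in $t$ when expressed in $\theta$. We centre $J$ at frequency $\omega$.

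The total loss of width is at most $2\beta+\eta$. By Cauchy's estimates, these changes alter $h''$, $x-\theta$ and $\partial_\theta x$ by $O(Q^{-1})$. These errors are summable over the stages, so the bounds $\frac14$ hold for all charts derived from Lemma 5. $\Box$

The next lemma shows that $\mathcal C$ is almost independent of the chart.

**Lemma 8.** *At a significant stage, suppose that $\Omega$ contains the disc $|k|\le\rho$, and that $s\ge\ln(R/|k|)$ there, with $e^{-q}\le\rho/R\le e^{-1}$. Then $\mathcal R$ extends to this disc, and*

$$\Big|\mathcal C+\frac{\mathcal R}{2q^2}\Big|\le2\Big(\frac\rho R\Big)^q\Big|\frac kR\Big|^q .$$

*In particular, if $R\ge q^{-C}$, the value of $\mathcal C/k^q$ at $0$ is $qV_q(1+o(1))$.*

**Proof:** By evenness, $g$ has an equilibrium on $\phi=0$. Within $q^Ce^{-q^4}$ of it, the implicit function theorem gives a true orbit with $\phi(0)=\phi(q/2)=0$. This orbit is $q$-periodic by reversibility. It is holomorphic and bounded in $k$, and its limit at $k=0$ is $x_j=j\omega_0$. So it is the orbit of Lemma 4.

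The Hessian determinant of $g$ at the equilibrium is $2\mathcal C+O(q^Ce^{-2q(s+Q^{-1/4})})$. Hence

$$|\mathcal C+\mathcal R/2q^2|\le e^{-2qs}+e^{-q^3}.$$

The left side vanishes to order $q$ at $0$, and the Schwarz lemma gives the estimate. For the last assertion take $\rho=e^{-q}R$ and use $V_q\ge4^{-q}$. $\Box$

## 5. A lower bound on the splitting of separatrices

Fix a stage and a number $\bar\beta$ with $1/\ln\ln q\le\bar\beta\le\min(\beta,q)$. Put

$$\tau=10^{-6}\bar\beta,\qquad K=e^{2\tau q},$$

and let $L$ be the multiple of $q$ nearest to $e^{\bar\beta q/1000}$. Take a chart of level $Q$ such that $\Omega$ contains the disc $|k|\le e^{-q}$, with $s\ge\ln(q^{-C}/|k|)$ there. Let $U$ be the component of $0$ in

$$\{s>\bar\beta/20,\ \ |\mathcal C|>e^{-q(s+\tau)}\}.$$

At $k=0$ the last inequality is read after division by $|k|^q$.

**Proposition 9.** *Suppose $0\in U$. There is a superharmonic function $\Pi\ge1$ on $U$ with the following property. If $k\in U$ is real, $s(k)\le\bar\beta/5$ and $\Pi(k)\le K\,\Pi(0)$, then $F_k$ has no invariant circle of rotation number $\alpha$.*

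Using the symmetry $(y,t)\mapsto(-y,-t)$, we may assume $\alpha>p/q$. In this section $\lesssim$ denotes an inequality up to a factor $e^{Cq^2}$. Note that $K,L\lesssim1$, and that $K$ exceeds any fixed power of $q$.

### 5.1 The passage near the singularity

Put $\psi=q\phi$, $P=qg_0''(0)I$ and $G=q^2g_0''(0)g$. Also put

$$W_\pm=\mathcal Ce^{\pm i\psi},\qquad\varrho=|P|+|W_+|^{1/2}+|W_-|^{1/2}.$$

On $U$ we have $e^{-qs}\le K^{1/2}|\mathcal C|$ and $|\mathcal C|\le L^{-49}$. By (5),

$$G=\tfrac12P^2-W_+-W_-+O(K^2\varrho^3)\qquad(\varrho\le1/K).\tag{6}$$

We call this the *coarse* normal form. Apply Lemma 6 once more, on $|W_\pm|\le K^{-3}L^{-1}$, with $r=L^{-1/2}$ and $a=1/q$. This gives the *fine* normal form $\tilde G$, with remainder at most $\epsilon_1=\exp(-L^{1/9})$.

The fine form is available wherever $\varrho\le L^{-0.55}$. The two forms and their coordinates differ by $\lesssim e^{-q^4}$. By Cauchy's estimates, $\tilde G$ also satisfies (6), with its own coefficient $\mathcal C$.

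The finite orbit segments used below satisfy $\varrho\le K^{-4}$, $1/\varrho\lesssim1$, $|\dot\varrho|\le C\varrho^2$ and $\int\varrho\,dt\le Cq^2$. In the norm $|\delta\psi|+|\delta P|/\varrho$, the variational equation has coefficients $O(\varrho)$. So errors in the initial point or in the vector field are amplified by a factor $\lesssim1$. In particular, true orbits follow those of $G$ within $e^{-q^3}$.

Let $E_0(k)$ and $E_\pi(k)$ be the critical values of $\tilde G$ on $\psi=0$ and $\psi=\pi$. They are holomorphic and $O(|\mathcal C|)$. Define $\zeta$ by $W_+=-2/\zeta^2$. For $K^5\le|\zeta|\le10L$, each energy level $O(|\mathcal C|)$ has a branch on which

$$P=\frac{2i}\zeta\big(1+O(K^2/|\zeta|)\big),\qquad\dot\zeta=1+O(K^2/|\zeta|).\tag{7}$$

Take $\zeta$ in the rectangle

$$\Sigma=\{|\mathrm{Re}\,\zeta+L|\le K^6,\ K^6\le\mathrm{Im}\,\zeta\le3L\}.$$

Start at time $0$ from the corresponding point of $\{\tilde G=E_\iota\}$, where $\iota\in\{0,\pi\}$. Follow the true flow for time $2L$. By (7) the orbit stays in the coarse domain and ends in the fine domain. Let $\mathcal S_\iota(k,\zeta)$ be the final value of $\tilde G-E_\iota$.

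There are $q$ branches of $\mathcal S_\iota$, one for each choice of $\phi$ modulo $2\pi$. Equivalently, there is one for each starting time modulo $q$. They are locally holomorphic on $U$ and bounded by $1$. We write $|\mathcal S_\iota|$ for the largest of their moduli. At $k=0$ the index $\iota$ plays no role.

### 5.2 The semi-standard limit

**Lemma 10.** *There is $\zeta_0\in\Sigma$ with $|\mathcal S(0,\zeta_0)|\ge\epsilon:=\exp(-K^{26})$.*

**Proof:** Suppose not. We construct an approximate solution of (2), with $k=0$, which is asymptotic to the resonance at both ends. We then show that its Fourier transform must both vanish and be positive at one point.

*Step 1: construction.* Use $z=ke^{i\phi}$. Bounded holomorphic functions on a chart have limits as $k\to0$ with $z$ fixed, and these limits are holomorphic at $z=0$. At an integer time $r$,

$$X=\ln z+ir\omega_0+\Xi(ze^{ir\omega_0},I).$$

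Here $\Xi(0,I)=0$, because $x-\theta$ is odd. In the coarse chart, $|\Xi|\le C\ln q$ on $|z|<R:=\lim|k|e^s$. By Lemma 8, $W_+=2(z/z_0)^q$ with $z_0>0$. Moreover $z_0\ge q^{-C}$ and $(z_0/R)^q\le K$.

Let $Z(t)$ be the orbit of $\tilde G$ on the level $0$ with $\zeta=iL$ and $z>0$ at $t=iL$. It is defined for $\mathrm{Im}\,t\ge2K^6$ and $|t|\ge L/2$. It satisfies $Z(-\bar t)=\overline{Z(t)}$ and

$$z=z_0(-it)^{-2/q}\big(1+O(K^3|t|^{-1}\ln|t|)\big),\qquad I=O(1/|t|).\tag{8}$$

Let $\hat X_r(t)$ be the $X$-coordinate of the point $Z(t)$ at time $r$. For functions of $(r,t)$ put

$$\Delta X_r(t)=X_{r+1}(t+1)-2X_r(t)+X_{r-1}(t-1).$$

The defect $\Delta\hat X+e^{\hat X}$ is a holomorphic function of $(ze^{ir\omega_0},I)$. It is $\lesssim\epsilon_1$ and vanishes at $z=0$.

In the box $|\mathrm{Re}\,t|\le L$, $2K^6\le\mathrm{Im}\,t\le2L$, continue $\hat X$ from the left by true orbits. Up to errors $\lesssim\epsilon_1$, the result does not depend on the starting time, and it equals $\hat X$ where $\mathrm{Im}\,t\ge L$.

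By our assumption, these orbits return within $\lesssim\epsilon$ of the zero level. So, near the right side of the box, the continuation equals

$$\hat X_r\big(t+\varphi(t-r)\big)$$

up to an error $\lesssim\epsilon$. The holomorphic phase $\varphi$ is $\lesssim e^{-q^3}$. It is $q$-periodic up to $\lesssim\epsilon$, and it is $\lesssim\epsilon$ at the top of the box.

Correct $\varphi$ by $\lesssim\epsilon$ to an exactly periodic function. Estimating its Fourier modes at the top, we may discard the non-positive ones. Then

$$|\varphi|\le e^{-2\pi(\mathrm{Im}\,t-4K^6)/q}.$$

Use $\hat X_r(t+\varphi(t-r))$ to the right of the box, and $\hat X$ to its left and above it. Patch the pieces by cutoffs. The $\bar\partial$-error is $\lesssim\epsilon$, is supported in $|\mathrm{Re}\,t|\le2L$, and decays exponentially above the box. Remove it by the Cauchy integral with weight $t^4$; the correction is $\lesssim\epsilon|t|^{-5}$.

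We obtain $X_r(t)$, holomorphic for $\mathrm{Im}\,t>5K^6$, with $X_{r+q}=X_r+2\pi ip$ and $|\dot X|\lesssim1/|t|$. Put $w=-\Delta X$. The function $e=\dot w-\dot Xw$ has $L^1$ norm $\lesssim\epsilon$ on horizontal lines.

Now replace $X$ by its average with $X^*_r(t)=\overline{X_{-r}(-\bar t)}$. Both $\dot X-\dot X^*$ and $w-w^*$ are

$$\lesssim\big(\epsilon+e^{-2\pi(\mathrm{Im}\,t-4K^6)/q}\big)/|t| .$$

The new defect is $\frac12(e+e^*)+\frac14(\dot X-\dot X^*)(w-w^*)$. Its last term is quadratic in these differences.

Write

$$w_r(t)=\sum_{n\bmod q}e^{inr\omega_0}\int_0^\infty\hat w(n,m)e^{imt}dm,\qquad D(n,m)=4\sin^2\frac{n\omega_0+m}2 .$$

By symmetry $\hat w$ is real. It is continuous for $m>0$, since $\dot w$ is integrable on horizontal lines. The transform of $\dot X$ is $im\hat w/D$. Estimating the transform of the defect on the line $\mathrm{Im}\,t=K^{25}$ gives

$$m\hat w=\frac{m\hat w}D*\hat w+O(e^{-K^{24}})\qquad(0<m\le2\pi/q),\tag{9}$$

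where the convolution is on $\mathbb Z/q\times\mathbb R_+$.

The transform of $\dot X$ is locally square integrable. Also $D$ vanishes at $m=2\pi/q$ when $np\equiv-1 \pmod q$. Therefore **$\hat w$ vanishes at that point.**

*Step 2: low frequencies.* We claim that

$$\hat w(n,m)>0\ \ \text{for all } n \text{ and } m\le e^{-q^3},\qquad\hat w(1,m)\ge1/K\ \ \text{for } m\le K^{-20}.\tag{10}$$

The flow of $\tilde G$ moves points of $I=0$ by $O(z^q)$. So, in the fine chart, the Taylor coefficients of $ze^{\Xi(z,0)}$ of order $n\le q$ obey the recursion of Section 3, up to errors $\lesssim\epsilon_1$. Solving it amplifies these errors by at most $e^{q^3}$. The coefficients are therefore $V_n(1+o(1))$.

By (8), for $1\le n\le q$, the component of $-\Delta\hat X$ along $e^{inr\omega_0}$ is

$$A_n(-it)^{-2n/q}\big(1+O(M|t|^{-1}\ln|t|)\big),\qquad A_n=V_nz_0^n(1+o(1)),\quad M\lesssim1.$$

For $n=1$ we may take $M=K^4$, by the bounds on $\Xi$ and $z_0/R$. For $n=1$ the formula also holds inside the box, up to $\lesssim e^{-q^3}$, because true orbits follow the coarse normal form there.

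On the line $\mathrm{Im}\,t=1/m$, the phase $\varphi$ and the patching add an error of $L^1$ norm $\lesssim e^{-q^3}$. When $m\le e^{-q^3}$ this norm is $\lesssim\epsilon m^4$. The function $(-it)^{-a}$ has transform $m^{a-1}/\Gamma(a)$. Estimating all error terms in $L^1$ on this line gives

$$\hat w(n,m)=\frac{A_n}{\Gamma(2n/q)}\,m^{2n/q-1}(1+o(1))$$

in both ranges of (10). This proves the claim.

*Step 3: positivity.* Let $m_*$ be the first $m>0$ at which some $\hat w(n,m)$ vanishes. Then $e^{-q^3}\le m_*\le2\pi/q$. For $m\le m_*$, use $D\le4$ in (9) and symmetrize the convolution:

$$\hat w\ge\tfrac18\,\hat w*\hat w-Ce^{-K^{24}}/m .$$

Given $n$, choose $l\equiv n \pmod q$ in $[K^{21},2K^{21}]$, and put $h=m_*/l$. Let $a_i$ be the minimum of $\hat w(i,m)$ on $|m-ih|\le(l-i)h/2l$. By (10), $a_1\ge1/K$. For $i<l$,

$$a_{i+1}\ge\frac h{8Kl}\,a_i-\frac Ch\,e^{-K^{24}}.$$

Since $h/(8Kl)\ge e^{-K}$, we get $\hat w(n,m_*)=a_l\ge e^{-K^{23}}$ for every $n$. This contradicts the choice of $m_*$. $\Box$

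### 5.3 Real parameters

**Lemma 11.** *Let $k\in U$ be real with $s(k)\le\bar\beta/5$. If $F_k$ has an invariant circle $\Gamma$ of rotation number $\alpha$, then for one value of $\iota$, $|\mathcal S_\iota(k,\cdot)|\le\exp(-L^{1/10})$ on $\Sigma$.*

**Proof:** After shifting $\psi$ by $\pi$ if necessary, assume $\mathcal C>0$. Put $T=(2\mathcal C)^{-1/2}$. Then $L^{24}\le T\lesssim1$ and $q^+\ge T^9$. Let $E$ be the value of $\tilde G$ at its saddles $\psi\equiv\pi$.

*Step 1: the circle follows the separatrix.* At $t=0$ the fine chart embeds the real annulus $|I|<r=L^{-1/2}$, because $\partial_\theta x>0$ and the Jacobian is $1$. Cauchy's estimate in the coarse chart shows that $x$ varies by $o(1/q)$ with $I$ on this annulus.

Choose $0<l<q$ and $l'$ with $lp-l'q=1$. The order of an orbit on $\Gamma$ is that of the rotation. So, for $0<j\le q^+/q$,

$$x_0<x_{jq}-2\pi jp<x_l-2\pi l'.$$

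As long as the orbit stays in the annulus, this gives

$$-o(1)\le\psi(jq)-\psi(0)\le2\pi+o(1)\qquad(0\le jq\le q^+).\tag{11}$$

The circle meets $|I|\le r/2$. Suppose instead that it lies above this annulus. The orbit starting at $I=r/4$ stays in the annulus for time $L$, and gains at least $\sqrt L/10$ on the rotation by $\omega$. By the twist condition, an orbit on $\Gamma$ would gain at least as much, which is impossible. If $\Gamma$ lies below, use $I=-r/4$.

Along true orbits, $\tilde G$ changes at a rate $\lesssim\epsilon_1$. A point of $\Gamma$ in $|I|\le r/2$ cannot have $\tilde G\ge E+T^{-3}$: its angle $\psi$ would change by $4\pi$ in time $O(T\ln T)$, against (11). By connectedness, all of $\Gamma$ lies in $|P|\le C/T$.

Energies in $[E-T^{-2}/2,\,E-T^{-3}]$ are excluded too, since they give librations violating (11). Every orbit on $\Gamma$ crosses $\psi\equiv\pi$, where $\tilde G\ge E$, and its energy varies too slowly to jump over this interval. Hence $|\tilde G-E|\le T^{-3}$ on $\Gamma$.

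By (11), $\Gamma$ follows the upper separatrix. An orbit spends time $O(T)$ between fixed small neighbourhoods of consecutive saddles. By (11) again, each visit to such a neighbourhood lasts at least $q^+/2$.

*Step 2: analytic continuation.* Use the variables $(\psi,TP)$ and a time step in $q\mathbb Z$ close to $T$. Near a saddle, the true map is $o(1)$-close to the time-one map of the pendulum. It is $\lesssim\epsilon_1$-close to the map generated by $\tilde G$. So it has a hyperbolic fixed point. Its local stable and unstable manifolds are holomorphic graphs over $\psi$, at distance $\lesssim\epsilon_1$ from $\{\tilde G=E\}$.

Parametrize the upper separatrix by $\psi=4\arctan e^{\sigma/T}-\pi$. Consider the region

$$|\mathrm{Re}\,\sigma|\le CT,\qquad|\mathrm{Im}\,\sigma|\le\pi T/2-K^5 .$$

There $\varrho$ is comparable to $1/\mathrm{dist}(\sigma,\pm i\pi T/2)$. By (6), the energy level is a graph over this region, and $\dot\sigma=1+O(K^2\varrho)$. So an orbit crossing the region drifts by at most $K^3$. Near the lower singularity, $\zeta$ is approximately $\sigma+i\pi T/2$.

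Let $C_1$ be a large constant, and let $\mathcal B$ be the rectangle

$$|\mathrm{Re}\,\sigma+C_1T|\le T,\qquad|\mathrm{Im}\,\sigma|\le\pi T/2-2K^5 .$$

For $\sigma\in\mathcal B$, take the point of the true local unstable manifold with this value of $\psi$. Flow it for a fixed time in $q\mathbb Z$ close to $2C_1T$. It arrives near the next saddle. Let $\mathcal S^*(\sigma)$ be its $P$-displacement from the true local stable manifold. This function is holomorphic and bounded by $1$.

For real $\sigma$, the circle $\Gamma$ has a point with the same $\psi$. By Step 1 and hyperbolicity, this point is within $e^{-cq^+/T}$ of the unstable manifold, and its image is as close to the stable manifold. Hence $|\mathcal S^*|\le e^{-cq^+/T}$ on the real segment of $\mathcal B$.

Consider points in the middle half of $\mathcal B$, at distance at least $1$ from its horizontal sides. Seen from them, the real segment has harmonic measure at least $c/T$. The two-constants theorem gives $|\mathcal S^*|\le e^{-cq^+/T^2}\le e^{-L}$ at these points.

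Finally, take a starting point in the definition of $\mathcal S_\iota$, where $E_\iota=E$. Its backward $\tilde G$-orbit stays in the fine domain and reaches this part of $\mathcal B$. So the starting point is $\lesssim\epsilon_1$-close to one of the true orbits just considered. After the passage near the singularity, that orbit conserves $\tilde G$ up to $\lesssim\epsilon_1$. Thus $|\mathcal S_\iota|\lesssim\epsilon_1+e^{-L}$. The argument applies between any two consecutive saddles, hence to all $q$ branches. $\Box$

**Proof of Proposition 9:** Put

$$\Pi(k)=1-\ln|\mathcal S_0(k,\zeta_0)|-\ln|\mathcal S_\pi(k,\zeta_0)|.$$

Lemma 10 gives $\Pi(0)\le3K^{26}$. By Lemma 11, an invariant circle would force $\Pi(k)\ge L^{1/10}>3K^{27}$. $\Box$

## 6. From the origin to a real parameter

This section uses only potential theory. Let $q_0$ be large and $q_{j+1}\ge\exp\sqrt{q_j}$, and put $\ell_j=\ln\ln q_j$. For $1\le j\le M$ let

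$$\beta_j\ge1/\ell_j,\qquad\bar\beta_j=\min(\beta_j,1),\qquad\tau_j=10^{-6}\bar\beta_j .$$

Let $0=\Lambda_1<\dots<\Lambda_M<1\le\Lambda_{M+1}$ satisfy $2\beta_j\le\Lambda_{j+1}-\Lambda_j\le3\beta_j$.

Start with the unit disc $\Omega_1$ of the $\kappa$-plane and $v_1=0$. On $\Omega_j$ we are given $u_j\le v_j$, where $q_ju_j$ is the logarithm of the modulus of a holomorphic function. Define

$$v_{j+1}=\max(u_j,v_j-\tau_j),\qquad S_j=-\ln|\kappa|-v_j,\qquad\Omega_{j+1}=\{\kappa\in\Omega_j:S_{j+1}>\Lambda_{j+1}\}.\tag{12}$$

Put $\delta_j=S_{j+1}-S_j\in[0,\tau_j]$, and $u_0=\delta_0=0$. With $r_j=q_j^{-C_0}$ and $e_j=q_j^{-1/30}$, we assume:

- **(H1)** There are constants $c_j$, $0\le j\le M$, with $c_0=0$, such that for $n\ge j$ one has $u_n\le c_j$ on $|\kappa|\le r_j$, and $u_n(0)\ge c_j-e_j$.
- **(H2)** $u_n(\kappa)\le u_n(0)+C(\ln1/|\kappa|)^{-1/50}$ for $|\kappa|\le1/3$.

Let $U_j$ be the component of $0$ in $\{\delta_j<\tau_j,\ S_j-\Lambda_j>\bar\beta_j/20\}$. It may be empty.

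**Proposition 12.** *Let $\Pi_j$ be positive superharmonic functions on $U_j$, piecewise analytic away from their poles. There are $N$ and a real $\kappa>0$ in $U_N$ such that*

$$S_N(\kappa)-\Lambda_N\le\bar\beta_N/5,\qquad\Pi_N(\kappa)\le\exp(q_N^{3/4})\,\Pi_N(0).$$

The main point is Lemma 13 below. It says that along most paths, $\delta_j$ can be large only for short runs of indices.

At non-smooth points, $|\nabla f|$ denotes the local Lipschitz constant. We use two standard inequalities, for a compactly supported Lipschitz function $\chi$. If $w>0$ is superharmonic, testing with $\chi^2/w$ gives Moser's inequality

$$\int\chi^2|\nabla\ln w|^2\le4\int|\nabla\chi|^2.\tag{13}$$

If $f\le f'$ are superharmonic and $\delta=f'-f$, testing with $\chi^2\delta$ gives

$$\int\chi^2|\nabla\delta|^2\le2\int\chi^2\delta\,d(-\Delta f')+4\int\delta^2|\nabla\chi|^2.\tag{14}$$

### 6.1 Good paths

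Let $F_j$ be the Riesz mass of $S_j$ in $\Omega_j$. The Dirichlet integral of $S_j$ over $\{S_j-\Lambda_j<d\}$ is at most $F_jd$.

Take a smooth cutoff $\chi$ of $S_j$, compactly supported in $\Omega_j$ and equal to $1$ where $S_j-\Lambda_j\ge\bar\beta_j/100$. Then $\|\Delta\chi\|_1\le CF_j/\bar\beta_j$. Since $0\le\delta_j\le\tau_j$, the mass of $S_{j+1}$ weighted by $\chi$ is at most $CF_j$. Hence $F_j\le C^j\le\ell_j$. By (14), also $\int\chi^2|\nabla\delta_j|^2\le C\tau_j\ell_j$.

Put $d_j=\ell_j^{-2}$ and $\lambda_j=e_j^{1/4}$. Cutting off $\delta_j$, $S_j$ and $S_{j+1}$, we obtain functions $\chi_j,\chi_j'$ with Dirichlet integrals at most $\ell_j^4$ and the following properties.

- For $0\le j<M$, $\chi_j$ is supported in $\{\delta_j<\tau_j,\ S_{j+1}>\Lambda_{j+1}+d_j\}$. It equals $1$ where $\delta_j\le\tau_j/2$ and $S_{j+1}\ge\Lambda_{j+1}+2d_j$. For $j=0$ there is no condition on $\delta_j$.
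- For $1\le j\le M$, $\chi_j'$ is supported in $U_j$. It equals $1$ at the points of $U_j$ where $\delta_j\le\tau_j/2$ and $S_j-\Lambda_j\ge\bar\beta_j/15$.

Let $M_j$ be the last $n\le M$ with $\Lambda_n\le\Lambda_{j+1}+d_j$. Near the support of $\chi_j$, the function $v_{j+1}=u_j$ is harmonic. So the functions

$$f_n=S_n-S_{j+1},\qquad j<n\le M_j+1,$$

are nonnegative, superharmonic and increasing in $n$ there. Put $w_j=f_{M_j+1}$, $\hat f_n=\min(f_n,2\lambda_j)$ and

$$g_j^2=\sum_{j<n\le M_j}|\nabla(\hat f_{n+1}-\hat f_n)|^2 .$$

By (13) applied to $\hat f_n+\lambda_j$, we have $\int\chi_j^2\,d(-\Delta\hat f_n)\le C\lambda_j\ell_j^4$. Since $\sum\tau_n\le1$, (14) then gives $\int\chi_j^2g_j^2\le C\lambda_j\ell_j^4$.

Define the density

$$\rho=\sum_j\chi_j\mathbf 1_{|\kappa|\ge r_j/2}\Big(\frac{|\nabla\ln(w_j+e_j)|}{(\ln q_j)^{3/4}}+\frac{g_j}{\lambda_j^{1/4}}\Big)+\sum_j\chi_j'\mathbf 1_{|\kappa|\ge e^{-q_j}}\frac{|\nabla\ln\Pi_j|}{q_j^{2/3}}.$$

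Then $\|\rho\|_2=o(1)$. There is a ray from the origin with the following properties, for all $j$.

- **(R1)** The integral of $\rho$ along the ray is at most $1/2$.
- **(R2)** $u_{M_j}\ge c_j-e_j^{1/2}$ on the part $|\kappa|\le r_j/2$.
- **(R3)** The integral of $g=(\sum_n|\nabla\delta_n|^2)^{1/2}$ on that part is at most $d_j/\ell_j$.
- **(R4)** If $\delta_j(0)\le\tau_j/2$, then $\Pi_j\le q_j\Pi_j(0)$ at the point of modulus $e^{-q_j}$.

We check that these fail for a proportion $o(1)$ of the directions.

For (R1), the mean over rays of the integral of a function supported in $r\le|\kappa|\le1$ is at most $\sqrt{\ln(1/r)}$ times its $L^2$ norm. Apply this to each term of $\rho$.

For (R2), the function $c_j-u_{M_j}$ is nonnegative and superharmonic on $|\kappa|<r_j$, and is at most $e_j$ at $0$. Use its Riesz representation and the inequality $|re^{i\theta}-y|\ge|y||\sin(\theta-\arg y)|$. They show that its supremum along the ray has mean at most $Ce_j$.

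For (R3), note that (H2) passes to each $v_n$. On the disc of radius $e^{-l}$, Green's formula applied to $v_{n+1}$ and to $\delta_n^2$ gives

$$\int\ln(e^{-l}/|\kappa|)\,|\nabla\delta_n|^2\le C\tau_nl^{-1/50}.$$

So the integral of $g$ over $2l\le\ln(1/|\kappa|)\le4l$ has mean at most $Cl^{-1/100}$. Summing over dyadic $l$ gives a mean at most $C(\ln q_j)^{-1/100}$.

For (R4), (H1) and the Schwarz lemma show that $u_j$ is almost constant on $|\kappa|\le2e^{-q_j}$. By (H2) this disc lies in $U_j$, and the mean value inequality applies.

A path $\gamma$ is *good* if it starts along this ray, leaves it only in $|\kappa|\ge1/10$, and has $\int_\gamma\rho\le1$. It is *$n$-deep* if it lies in $\Omega_n$ and $S_{j+1}\ge\Lambda_{j+1}+2d_j$ on it for all $j<n$. An index $j$ is *free* for $\gamma$ if $\delta_j\le\tau_j/2$ on $\gamma$. The index $0$ is always free.

**Lemma 13.** *Let $\gamma$ be good and $n$-deep, and let $j<n$ be free for $\gamma$. Then:*

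*(a) $w_j\le\lambda_j$ on $\gamma$;*

*(b) if $n'\le n$ and no index in $(j,n']$ is free, then $\Lambda_{n'+1}-\Lambda_{j+1}\le d_j$.*

**Proof:** (a) On $|\kappa|\le r_j/2$, (R2) gives $w_j\le c_j-u_{M_j}\le e_j^{1/2}$. Further along $\gamma$ we have $\chi_j=1$, so $\ln(w_j+e_j)$ varies by at most $(\ln q_j)^{3/4}$.

(b) We use downward induction on $j$, for all paths at once. Take a minimal $n'$ violating the conclusion; then $n'\le M_j$.

Put $n_0=j$ and let $\gamma_0$ be the constant path at $0$. Let $n_{m+1}$ be the first index in $(n_m,n']$ which is free for $\gamma_m$. Let $\gamma_{m+1}$ be the longest initial part of $\gamma$ for which $n_{m+1}$ is free. The paths $\gamma_m$ increase.

The indices $i$ before $n_1$ have $\delta_i(0)>\tau_i/2$. By (a), their $\tau_i$ add up to at most $2\lambda_j$. For $m\ge1$, the indices after $n_m$ and before $n_{m+1}$ (or up to $n'$) contribute at most $d_{n_m}$ to $\Lambda_{n'+1}-\Lambda_{j+1}$, by induction. In particular $n_{m+1}\le M_{n_m}$.

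Therefore, by (a), $\delta_{n_{m+1}}\le\lambda_{n_m}$ at the end of $\gamma_m$. At the end of $\gamma_{m+1}$ it equals $\tau_{n_{m+1}}/2$. These increases take place on disjoint parts of $\gamma$. Hence

$$\tfrac12\sum_{m\ge1}\tau_{n_m}\le\sum_{i\ge j}\lambda_i+\int_{\gamma\cap\{|\kappa|\le r_j/2\}}g+\int_{\gamma\cap\{|\kappa|\ge r_j/2\}}g_j=o(d_j).$$

For these small $\tau_i$ we have $\Lambda_{i+1}-\Lambda_i\le C\tau_i$. Also $\sum_{i>j}d_i=o(d_j)$. So $\Lambda_{n'+1}-\Lambda_{j+1}=o(d_j)$, a contradiction. $\Box$

### 6.2 Level curves

**Proof of Proposition 12:** Define the *exit level* of $\kappa\in\Omega_l\setminus\Omega_{l+1}$ to be $S_{l+1}(\kappa)$. Let $\nu$ be the image of the measure $\rho^2\,dA$ under this function. Choose $N\le M$ and $\Lambda_*$ such that

$$\Lambda_*-\Lambda_N\in[\bar\beta_N/8,\bar\beta_N/6],\qquad\Lambda_*-\Lambda_{j+1}\ge1/\ell_j\ \ (j<N),\qquad\nu[\Lambda_*-d,\Lambda_*]\le\|\rho\|_2\,d\ \ (d>0).\tag{15}$$

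The first condition holds, for some $N$, on a set of measure at least $1/72$. The other two exclude a set of measure $o(1)$, the last by the Hardy–Littlewood maximal theorem. Note that

$$\tau_n\le10^{-5}\big(\min(\Lambda_{n+1},\Lambda_*)-\Lambda_n\big)\qquad(n\le N).\tag{16}$$

Let $d$ run through the numbers $2^{-m}\Lambda_*$, $m\ge0$, which exceed $\bar\beta_N/100$. Let $i=i(d)$ be the last index with $\Lambda_i\le\Lambda_*-d$. For $l$ in

$$J_d=[\Lambda_*-0.45d,\ \Lambda_*-0.3d],$$

let $A_d(l)$ be the component of $0$ in $\{S_{i+1}>l\}$. By (16) it is relatively compact in $\Omega_i$. It is simply connected by the minimum principle, and for almost every $l$ its boundary is a piecewise analytic Jordan curve. Again by (16), points with $S_{i+1}\in J_d$ have exit level in $[\Lambda_*-d,\Lambda_*]$.

Let $F(d)$ be the Riesz mass of $S_{i+1}$ in the largest of these domains. We prove by induction that $F(d)\le C$. For $d=\Lambda_*$ this follows from the first estimate of Section 6.1.

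Suppose $F(d)\le C$. The coarea formula and (15) give

$$\int_{J_d}dl\int_{\partial A_d(l)}\rho\le\big(\|\rho\|_2F(d)\big)^{1/2}d=o(d).$$

So there are $l_1<l_2$ in $J_d$, with $l_2-l_1\ge d/20$, whose curves carry a $\rho$-integral at most $1/2$. Following the ray and then either curve gives a good path.

Put $n=i(d/2)$. These paths are $n$-deep. Indeed, for $j<n$ we have $\Lambda_*-\Lambda_{j+1}\ge d/2$, so (15) and (16) give

$$S_{j+1}-\Lambda_{j+1}\ge\tfrac1{11}(\Lambda_*-\Lambda_{j+1})\ge2d_j .$$

If $n=i$, then $F(d/2)\le F(d)$. If $n>i$, let $j\le i$ be the last free index for one of the two paths. Lemma 13(b) and (15) give $1/\ell_j\le d+d_j$. Apply Lemma 13 from each free index to the next. On that path,

$$0\le S_{n+1}-S_{i+1}\le\sum_{j'\ge j}\lambda_{j'}\le d^2/\ell_0 .$$

The annulus between the two curves has capacity at most $F(d)/(l_2-l_1)$, by the Dirichlet principle. Apply Green's formula to $S_{n+1}$ and the capacitary potential. It shows that the mass of $S_{n+1}$ in $A_d(l_2)$ is at most $F(d)(1+20d/\ell_0)$. This domain contains $A_{d/2}(l)$ for all $l\in J_{d/2}$. The product of these factors is at most $2$, which completes the induction.

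For the last $d$ we have $i(d)=i(d/2)=N$. The curve $\partial A_d(l_1)$ surrounds $0$, so it meets the positive real axis. We get a good $N$-deep path ending at a real point $\kappa>0$.

The index $N$ is free for this path. Otherwise Lemma 13(b) would give $\Lambda_{N+1}-\Lambda_{j+1}\le d_j$ for some $j<N$, against (15). Along the path $S_N-\Lambda_N\ge\bar\beta_N/10$, and at its end $S_N-\Lambda_N\le\bar\beta_N/6$. So $\chi_N'=1$ on the path. By (R4) and the definition of $\rho$,

$$\Pi_N(\kappa)\le q_N\exp(q_N^{2/3})\,\Pi_N(0).\qquad\Box$$

## 7. Proof of the main result

We return to the numbering of the stages in Section 2, and assume $B(\alpha)=\infty$.

**First case: $\beta_i>q_i$ for infinitely many $i$.** At such a stage take the chart of Lemma 5, and $\bar\beta=q$. By Lemmas 3 and 8, $|\mathcal C/k^q|$ at $0$ is at least $e^{-Cq\eta}$ times its upper bound on $|k|<Q^{-C_0}$. By the Schwarz lemma, $U$ is then the whole disc $\{s>q/20\}$.

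Let $\rho$ be the radius at which $s=q/10$. By the Riesz representation, the mean of $\Pi$ over the real segment $[\rho/4,\rho/2]$ is at most $C\,\Pi(0)$. So Proposition 9 applies to some $k$ in this segment. These parameters tend to $0$.

**Second case: $\beta_i\le q_i$ for all $i\ge i_0$.** Here $i_0$ may be taken arbitrarily large. Let $i_0\le i\le n$. Lemma 5 at stage $i$, followed by Lemma 7 with $\tau=0$, gives a chart of level $Q_n$ and width $\ln(R_{i,n}/|k|)$, where

$$-\ln R_{i,n}=b(Q_i)+10\eta_i+\sum_{i\le l<n}(2\beta_l+\eta_l).$$

By Lemma 3, $R_{i,n}\ge q_n^{-C}$. If stage $n$ is significant, Lemmas 3 and 8 give

$$e^{-15q_n\eta_i}\le V_{q_n}R_{i,n}^{q_n}\le1.\tag{17}$$

Follow the charts issued from $i_0$ until a significant stage $n$ at which $R_*:=R_{i_0,n}<Q_{i_0}^{-C_0}$. Put $\kappa=k/R_*$. The width is now $-\ln|\kappa|$, over the unit disc.

Renumber the significant stages from this one on as $j=1,2,\dots$, and put $q_0=\ln Q_{i_0}$. Let $\Lambda_j$ be the sum of $2\beta+\eta$ over all stages from $j=1$ up to, but excluding, $j$. Let $M$ be the last index with $\Lambda_M<1$.

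Continue with Lemma 7, using $\tau=10^{-6}\min(\beta,1)$ at the significant stages and $\tau=0$ at the others. Put

$$u_j=\frac1{q_j}\ln|\mathcal C_j/\kappa^{q_j}|-\Lambda_j .$$

The width at stage $j$ is then $S_j-\Lambda_j$, where $S_j$ is given by (12).

It remains to check (H1) and (H2). Let $i\ge i_0$ be any stage not later than the significant stage $j$, and let $n$ be the original index of $j$. By (17), the radii $R_{i,n}$ and $R_{i_0,n}$ have ratio $1+o(1)$. Compare our chart with the one issued from $i$, using Lemma 8 for both. We obtain

$$u_j\le c^{(i)}\ \text{ on }|\kappa|\le Q_i^{-C_0},\qquad u_j(0)\ge c^{(i)}-C\eta_i,\tag{18}$$

where $c^{(i)}=\ln(R_{i_0,n}/R_{i,n})+\eta_i$ does not depend on $n$. Moreover $u_j\le0$ everywhere, and $u_j(0)\ge-C\eta_{i_0}$. This gives (H1).

For (H2), we distinguish four ranges.

- If $|\kappa|\ge Q_{i_0}^{-C_0}$, use $u_j\le0\le u_j(0)+C\eta_{i_0}$.
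- If $Q_{i+1}^{-C_0}\le|\kappa|\le Q_i^{-C_0}$ with $i<n$, then $\ln(1/|\kappa|)\le C_0q_i^2\le C_0Q_i^{10}$, and (18) applies.
- If $e^{-q_n}\le|\kappa|\le Q_n^{-C_0}$, use (18) with $i=n$.
- If $|\kappa|\le e^{-q_n}$, use (18) with $i=n$ and the Schwarz lemma.

The set $U_j$ of Section 6 is the set $U$ of Section 5, with $\bar\beta=\min(\beta,1)$. When it is not empty, let $\Pi_j$ be the function of Proposition 9. Proposition 12 gives $N$ and a real $k\in U_N$ with

$$s(k)\le\bar\beta_N/5,\qquad\Pi_N(k)\le K\,\Pi_N(0).$$

By Proposition 9, $F_k$ has no invariant circle of rotation number $\alpha$. Since $0<k<Q_{i_0}^{-C_0}$ and $i_0$ is arbitrary, Theorem 1 is proved. $\Box$

## 8. Appendix

**Proof of Lemma 6:** In the variables $(\phi,I)$ the Hamiltonian is $g+f$, where $g=g_0+g_*$ and $f$ is $q$-periodic in $t$. Let $\bar f$ be its time average. Let $\chi$ be the primitive in $t$ of $\bar f-f$ with mean zero, so that $|\chi|\le Cq\epsilon$.

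The function $f$ is invariant under $(\phi,t)\mapsto(\phi+\omega_0,t-1)$. Hence $\bar f$ is $2\pi/q$-periodic, and $\chi$ is $1$-periodic in $t$ when expressed in $\theta$. Reversibility makes $\chi$ odd in $(\phi,t)$.

The time-one flow of $\chi$, at frozen $t$, replaces $g+f$ by $g+\bar f+f_+$. Here $f_+$ is an average of the Poisson brackets $\{g+\lambda f+(1-\lambda)\bar f,\chi\}$, $0\le\lambda\le1$, along that flow. Put $m=\lceil(qr)^{-1/4}\rceil$, and give up $a/m$ in the angle and $r/m$ in the action. Then

$$|f_+|\le Cm^2\,\frac{r^2\cdot q\epsilon}{ar}\le\epsilon/3 .$$

Repeat this $m$ times. Then absorb the mean of the new terms in $g_0$, and recentre $I$ at its critical point. $\Box$

**Proof of Lemma 5:** Put $R=e^{-b(Q)}$, and let $\Phi^0$ be the truncation of $\Phi$ at order $\sqrt Q$. At frequency $\omega$ we have $|\Phi^0|\le8/\eta$ on $|z|\le Re^{-\eta}$. By Cauchy's estimate, the terms of $ze^{\Phi^0}$ of order above $\sqrt Q$ add up to at most $e^{-Q^{1/4}}$ on $|z|\le Re^{-2\eta}$.

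Since $V_n\le4\Phi_n$, it follows that $|ze^{\Phi^0}|\le C/\eta$ there. By positivity, $|\Phi^0|\le C\ln Q$.

At frequency $\nu=\omega+I$ with $|I|\le3Q^{-4}$, each divisor involved changes by a factor $1+O(Q^{-2})$. So the same bounds hold on $|z|\le Re^{-3\eta}$.

With $u=ke^{i\theta}$ and $v=ke^{-i\theta}$, put

$$x(\theta)=\theta-i\Phi^0(u)+i\Phi^0(v),\qquad y(\theta)=\tfrac12\big(x(\theta+\nu)-x(\theta-\nu)\big).$$

Consider the defect of $x$ in equation (1), and the Jacobian of $(\theta,I)\mapsto(x,y)$ minus $1$. Both are holomorphic in $(u,v)$ and bounded by $Q^C$.

On the axes $u=0$ and $v=0$, both vanish to order $\sqrt Q$. For the Jacobian, the reason is that the Jacobian of an exact formal solution is invariant under $\theta\mapsto\theta+\nu$. Therefore, for $|u|,|v|\le Re^{-5\eta}$, both are at most

$$\epsilon=e^{-Q^{1/4}}+Q^C|k|^2 .$$

For $|t|\le\frac12$, let $\Psi_t(\theta,I)$ be the true solution at time $t$ starting from $(x,y)(\theta-t\nu)$. The flow is explicit, so $\Psi_{1/2}-\Psi_{-1/2}=O(Q^C\epsilon)$. The family

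$$\Psi_t-t(\Psi_{1/2}-\Psi_{-1/2})$$

is periodic in $t$ and symmetric. Up to $O(Q^C\epsilon)$, it has Jacobian $1$ and conjugates the flow to $\dot\theta=\omega+I$, $\dot I=0$.

Replace $I$ by the function $J$ such that $\partial_IJ$ is this Jacobian, and such that $J|_{I=0}$ is the variation of $\frac1{2\pi}\oint y\,dx$ since $t=0$. Then $J-I=O(Q^C\epsilon)$. The change is now symplectic, and the new flow has a single-valued Hamiltonian

$$\omega J+\tfrac12J^2+O(Q^C\epsilon).$$

For $|k|<Q^{-C_0}$ with $C_0$ large, the remainder is at most $Q^{-1000}$. Near real $\theta$ we have $x-\theta=O(Q^C\epsilon+Q^C|k|)$, which gives the bound on $\partial_\theta x$. $\Box$
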